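# Ax's theorem for exponential sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We expand each finite field by the group of its multiplicative characters and by all bounded normalized exponential sums. These include Gauss sums, Kloosterman sums and Frobenius traces of curves at their true square-root size. We prove that the resulting continuous theory of all finite fields eliminates quantifiers, is decidable, and is supersimple. As a consequence, one algorithm decides all identities between algebraic families of character sums, finds the optimal exponent in the estimate for any such family, and computes the optimal constant to any precision.

## 1. Introduction

Ax [Ax] proved that the theory of finite fields is decidable. Chatzidakis, van den Dries and Macintyre [CDM] constructed the definable measure that underlies its supersimplicity. These results rest on estimates for numbers of points. Van den Dries and Hrushovski asked whether character sums also yield tame structures, and Kowalski [Ko] asked a related question; see the introduction of [T]. The best previous answers are the following.

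* Hakobyan and Tran [HT] showed that $(\overline{\mathbb F}_p,\mathbb C;\chi)$ is decidable and $\omega$-stable when $\chi$ is an injective multiplicative character. Tran [T] treated the circular order induced by $\chi$.
* Hrushovski [H] treated finite fields with one additive character, in continuous logic and in the limit $p\to\infty$. He proved decidability, simplicity, a quantifier elimination, and definability of averages.
* Ludwig [Lu] extended quantifier elimination and simplicity to include one sufficiently generic multiplicative character.

These languages contain characters, but they see a character sum at most through its average. Any sum with a power saving then becomes zero in the limit. They also do not allow quantification over multiplicative characters. We remove both restrictions, in all characteristics.

### Statement of results

Let $k$ denote a finite field of order $q$ and characteristic $p$, and put $\hat k=\operatorname{Hom}(k^\times,\mathbb C^\times)$. A **point** is a tuple $P=(k,\psi,a,\chi)$, where $\psi$ is a nontrivial additive character, $a\in k^m$ and $\chi\in\hat k^r$.

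Take an affine scheme $X$ of finite type over $\mathbb Z$, a morphism $\pi:X\to\mathbb A^m$, a regular function $f$, and units $g_1,\dots,g_r$ on $X$. They define a **basic sum**
$$
P\longmapsto\sum_{x\in X(k),\ \pi(x)=a}\psi(f(x))\,\chi_1(g_1(x))\cdots\chi_r(g_r(x)).
$$
A **sum** is a finite combination
$$
S=\sum_\nu c_\nu q^{w_\nu/2}S_\nu,\qquad c_\nu\in\mathbb Q(i),\quad w_\nu\in\mathbb Z,\quad S_\nu\text{ basic}.
$$
It is **bounded** if $\sup_P|S(P)|<\infty$. Examples are $\psi(a)$, $\chi(a)$, $q^{-1/2}$, the indicator of a polynomial equation, and
$$
q^{-1/2}\sum_{x\ne0}\psi(x)\chi(x),\qquad
q^{-(n-1)/2}\sum_{x_1\cdots x_n=a\ne0}\psi\Big(\sum x_i\Big)\prod\chi_i(x_i).
$$

A **formula** is a real function built from the real and imaginary parts of bounded sums and the indicator of equality of characters. We allow rational constants, the operations $+,\times,\max,\min$, and the quantifiers $\max_y$, $\min_y$ and $\mathbb E_y$ (average). The variable $y$ may range over $k$ or over $\hat k$.

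**Theorem A (quantifier elimination).** *Given a formula $\varphi$ and a rational $\varepsilon>0$, one can compute a bounded sum $S$ with $|\varphi(P)-S(P)|\le\varepsilon$ at every point over every finite field.*

**Theorem B (decidability).** *Given a formula $\varphi$, one can compute to any prescribed precision the numbers*
$$
\sup_P\varphi(P),\qquad \limsup_{q\to\infty}\varphi(P),\qquad \limsup_{p\to\infty}\varphi(P).
$$

Let $\mathrm{FS}$ be the common continuous theory of the two-sorted structures $(k,\hat k)$, for all $k$ and $\psi$. The language has the ring and group operations, discrete equality, and a predicate for every bounded sum. Theorem A gives quantifier elimination for $\mathrm{FS}$. Theorem B, applied to $-|\varphi-c|$ for rational $c$, computes the closure of the set of values of a sentence $\varphi$. So $\mathrm{FS}$ and its characteristic-zero extension are decidable in the sense of [H].

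**Theorem C (supersimplicity).** *Every infinite model $(F,\Gamma)$ of $\mathrm{FS}$ has a supersimple theory, with both sorts of SU-rank one. Forking independence is algebraic independence in $F$ over $F_0$, together with linear independence in $\Gamma\otimes\mathbb Q$.*

Here $F_0=\mathbb Q$ in characteristic zero. In characteristic $p$, it is generated by the nonzero $c$ such that $\psi((x^p-x)/c)=1$ for all $x$; these form one coset of $\mathbb F_p^\times$.

The following consequence can be stated without logic.

**Corollary D (optimal estimates).** *It is decidable whether a sum is bounded. If $S$ is an integer combination of basic sums, it is decidable whether $S$ vanishes identically. If it does not, there is a computable integer $w\ge0$ with*
$$
0<\limsup_{q\to\infty}q^{-w/2}|S|<\infty .
$$
*This limit is an algebraic number. Both it and the least $C$ for which $|S|\le Cq^{w/2}$ always holds can be computed to any precision.*

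Approximation cannot be replaced by exact comparison.

**Proposition E.** *It is undecidable whether a given sum vanishes at some point. It is also undecidable whether a given real bounded sum satisfies $\sup S\le0$.*

Theorems A and C apply in particular to prime fields with $\psi(x)=e^{2\pi ix/p}$ and their ultraproducts. We do not claim decidability for prime fields alone, which involves open equidistribution problems already in [H]. Our algorithms use exhaustive search, and we give no complexity bounds.

### Method

The key is Theorem 4.2. It bounds each nonexceptional value of a sum by a moment, with a constant that is polynomial in the order of the moment and independent of the monodromy group. Moments are again sums, so quantifiers can be eliminated without determining any monodromy group. The proof uses the equidistribution formalisms of Deligne [D2] and Katz [K2]. Section 3 shows that the exceptional values are controlled by sums too.

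Decidability then reduces to a question about Frobenius eigenvalues of varieties over $\mathbb Q$. The Sato–Tate and Tate conjectures are not needed. Powers of normalized Frobenius eigenvalues fill out a finite union of subgroups of a torus, and containment in such a union can be tested by the Faltings–Serre method.

## 2. Sums and their weights

Sums are closed under products, by taking fibre products over $\mathbb A^m$. They are closed under complex conjugation, and under substitution of integer polynomials for field variables and monomials for character variables. Indicators of constructible sets are sums.

Sums are also closed under summation over a variable. For a field variable, forget a coordinate of $\pi$. For the variable $\chi_i$, replace $X$ by $\{g_i=1\}$ and multiply by $q-1$.

**Lemma 2.1.** *Let $s_n=\sum c_\alpha\alpha^n$ be a nonempty finite sum with distinct nonzero $\alpha$ and nonzero $c_\alpha$. Put $R=\max|\alpha|$. Then*
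$$
\limsup_n |s_n|^2R^{-2n}\ge\sum_{|\alpha|=R}|c_\alpha|^2 .
$$

*Proof.* The right side is the Cesàro limit of $|s_n|^2R^{-2n}$. ∎

For each $p$, fix $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Write $\mathcal L_\psi$ and $\mathcal L_\chi$ for the Artin–Schreier and Kummer sheaves. Let $k_n/k$ be the extension of degree $n$, and put
$$
P_n=(k_n,\ \psi\circ\mathrm{Tr},\ a,\ \chi\circ\mathrm{Norm}).
$$

A basic sum $S_\nu$ is the alternating trace of Frobenius on
$$
H^*_c\big(X_{a,\bar k},\ \mathcal L_\psi(f)\otimes\textstyle\bigotimes_i\mathcal L_{\chi_i}(g_i)\big).
$$
Katz [K1, Theorem 12] gives an explicit bound $b_\nu$ for the total dimension of this cohomology, independent of $P$. Fix a computable integer $B(S)\ge\sum_\nu(1+|c_\nu|)b_\nu$. By [D2, §3.3],
$$
S(P_n)=\sum_\alpha c_\alpha\alpha^n\qquad(n\ge1),
$$
where the $\alpha$ are distinct algebraic numbers with $|\alpha|\in q^{\mathbb Z/2}$. There are at most $B(S)$ terms, and $\sum|c_\alpha|\le B(S)$. Each $c_\alpha$ is an integer combination of the $c_\nu$.

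Define the **weight-zero part** $S^\circ$ by
$$
S^\circ(P_n)=\sum_{|\alpha|=1}c_\alpha\alpha^n .
$$
If $S$ is bounded, Lemma 2.1 excludes terms with $|\alpha|>1$. Thus, for bounded $S$,
$$
|S|\le B(S),\qquad |S-S^\circ|\le B(S)\,q^{-1/2}. \tag{2.1}
$$

## 3. Exceptional values of a variable

Consider a basic sum $S(P,y)$ with a distinguished variable $y$. Here $P=(k,\psi,a,\chi)$ supplies the other variables. Let $X_a$ be the fibre over $a$, and put $\mathcal L=\mathcal L_\psi(f)\otimes\bigotimes_i\mathcal L_{\chi_i}(g_i)$.

If $y$ is a field variable, let $h:X_a\to\mathbb A^1$ be the corresponding coordinate of $\pi$. If $y$ is a character variable, let $h:X_a\to\mathbb G_m$ be the corresponding unit. Put $\mathcal K=Rh_!\mathcal L$, with trace function $t_{\mathcal K}$. In the two cases,
$$
S(P_n,y)=t_{\mathcal K}(y),\qquad\text{respectively}\qquad S(P_n,y)=\sum_{x\in k_n^\times}t_{\mathcal K}(x)\,y(x).
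$$

Let $\jmath:\mathbb G_m\to\mathbb P^1$ be the inclusion. A complex $\mathcal F$ on $\mathbb G_m$ is **clean** if $\jmath_!\mathcal F\to R\jmath_*\mathcal F$ is an isomorphism. A field element $y$ is **regular** if the cohomology sheaves of $\mathcal K$ are lisse at $y$. A character $y$ is **regular** if $\mathcal K\otimes\mathcal L_y$ is clean. For a general sum, regular means regular for each basic sum in its presentation.

The next result is in the tradition of the stratification and generic vanishing theorems of [KL], [GL] and [FFK]. We need it uniformly and effectively in all the data. Write $\psi(x)=\exp(2\pi i\,\mathrm{Tr}(cx)/p)$ with $c\in k^\times$.

**Proposition 3.1.** *From a basic sum one can compute an integer $d$, and in case (b) further data, with the following properties.*

*(a) If $y$ is a character variable, then $y$ is regular unless $y^{e_0}\prod\chi_i^{e_i}=1$ for some integers with $1\le e_0\le d$ and $|e_i|\le d$.*

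*(b) If $y$ is a field variable, there are an integer $N\ge1$, a constructible set $Z$ over $\mathbb Z[1/N]$, and constructible sets $Z_p$ over $\mathbb F_p$ for $p\mid N$. The element $y$ is regular unless $p\nmid N$ and $(a,y)\in Z$, or $p\mid N$ and $(a,c,y)\in Z_p$. Each of these sets has at most $d$ geometric points for each value of the coordinates other than $y$.*

*Proof.* **Step 1: resolutions.** Work over an algebraically closed field $\Omega$. Let $C$ be a point or a smooth affine curve. Consider a $C$-scheme of finite type equipped with a function $f$ and finitely many units. Call it *prepared* if it equals $\bar X\setminus\Delta$, where:

* $\bar X$ is smooth and projective over $C$;
* $\Delta$ is a relative strict normal crossings divisor;
* $f$ and the units extend to morphisms $\bar X\to\mathbb P^1$;
* the orders of the poles of $f$ are invertible in $\Omega$.

A *resolution* is a finite partition into locally closed subvarieties $X_\nu$, smooth over $C$ and of pure dimension, together with projective surjections $\rho:X'_\nu\to X_\nu$. Each $X'_\nu$ must be prepared and have the same pure dimension as $X_\nu$.

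Suppose that $\operatorname{char}\Omega=0$ or $f=0$. Then resolutions exist when $C$ is a point. To see this, take a smooth dense affine open subset of the reduced scheme, and compactify it so that the functions extend. Apply de Jong's theorem [dJ, Theorem 4.1] to the boundary. Treat the complement of the open subset by induction on dimension.

For a scheme over $\mathbb A^1$, apply this to the geometric generic fibre and spread out. We obtain a resolution after base change along a quasi-finite map $C\to\mathbb A^1$ with cofinite image.

Since $X_\nu$ and $X'_\nu$ are smooth of the same dimension, Poincaré duality gives a trace $R\rho_*\overline{\mathbb Q}_\ell\to\overline{\mathbb Q}_\ell$. Its composition with the unit map is multiplication by the generic degree. Hence $\mathcal L|_{X_\nu}$ is a direct summand of $R\rho_*\rho^*\mathcal L$. Lissity and cleanness pass to cones and direct summands. So, given a resolution, it suffices to check them in the prepared case.

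**Step 2: the local form.** Let $\Omega=\bar k$, and consider a prepared scheme. Near a closed point of $\bar X$, choose relative étale coordinates $u_1,\dots,u_n$ centred there, with $\Delta=\{u_1\cdots u_t=0\}$.

Each given unit is a monomial times a local unit. Either $f$ is regular at the point, or $1/f$ is a nonconstant monomial $u^\beta$ times a local unit. In the second case, extracting a root of order prime to $p$ absorbs this unit into a coordinate. Kummer sheaves of local units and Artin–Schreier sheaves of regular functions are étale locally trivial. Our sheaves therefore have the local form
$$
\mathcal M=\mathcal L_\psi(f_0)\otimes\bigotimes_{i\le t}\mathcal L_{\tau_i}(u_i),\qquad f_0=0\ \text{ or }\ f_0=u^{-\beta}. \tag{3.1}
$$

In particular, the extension by zero of $\mathcal L$ to $\bar X$ is locally pulled back from the first factor of $\mathbb A^n\times C$. It is therefore locally acyclic over $C$, and its proper direct image has lisse cohomology [D1, Th. finitude, 2.16 and Appendice].

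A sheaf on a smooth curve is lisse at a point exactly when its specialization map there is bijective. This can be checked after pullback along $C\to\mathbb A^1$. Thus, in case (b), *$y$ is regular if it lies in the image of a curve $C$ over which $X_a$ has a resolution.*

**Step 3: cleanness.** In case (a), take $C$ to be a point and include $h$ among the units. Suppose all the units have orders in $[-d,d]$ along $\Delta$, and suppose $y$ satisfies none of the relations in (a). Write $\mathcal M=\mathcal L\otimes\mathcal L_y(h)$ locally in the form (3.1). Then $\tau_i\ne1$ whenever $h$ has a zero or pole along $u_i=0$.

Consider the inclusions
$$
\bar X\setminus\Delta\xrightarrow{\ \iota_1\ }h^{-1}(\mathbb G_m)\xrightarrow{\ \iota_2\ }\bar X,
$$
and put $\mathcal N=R\iota_{2*}\iota_{1!}\mathcal M$. By proper base change, it suffices to show that $\mathcal N$ vanishes at each closed point of $h^{-1}\{0,\infty\}$. We may work at the origin of $\mathbb A^n$. We construct a variety $\Sigma$ containing a curve $\Lambda$, two maps $p_1,p_2:\Sigma\to\mathbb A^n$, and a lisse rank-one sheaf $\mathcal T$ on $\Sigma$. The map $p_1$ is always the projection.

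* If $f_0=0$, choose $i$ with $\tau_i\ne1$. Let $\Sigma=\mathbb A^n\times\mathbb G_m$, with last coordinate $s$, and let $p_2$ multiply $u_i$ by $s$. Put $\Lambda=\{u=0\}$ and $\mathcal T=\mathcal L_{\tau_i}(s)$.
* If $f_0=u^{-\beta}$, say with $\beta_1>0$, let
$$
\Sigma=\{(u,s,v)\in\mathbb A^n\times\mathbb A^1\times\mathbb G_m:\ v^{\beta_1}=1+su^\beta\}.
$$
Let $p_2$ divide $u_1$ by $v$, so that $p_2^*f_0=f_0+s$. Put $\Lambda=\{u=0,\ v=1\}$ and $\mathcal T=\mathcal L_\psi(s)\otimes\mathcal L_{\tau_1}(v^{-1})$.

In both cases $p_1$ and $p_2$ are smooth near $\Lambda$ and send $\Lambda$ to the origin. They give the same inverse image of each coordinate hyperplane, and $p_2^*\mathcal M\simeq p_1^*\mathcal M\otimes\mathcal T$. Smooth base change and the projection formula give $p_2^*\mathcal N\simeq p_1^*\mathcal N\otimes\mathcal T$ near $\Lambda$.

On $\Lambda$, the constant complex with value the stalk $\mathcal N_0$ is therefore isomorphic to its twist by the nonconstant sheaf $\mathcal T|_\Lambda$. This forces $\mathcal N_0=0$.

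**Step 4: uniformity.** A resolution, including its base $C$, is described on finitely many affine charts by finitely many polynomials. Its defining properties are certified by finitely many polynomial identities, using the Nullstellensatz and the Jacobian criterion. Say it has *size at most $d$* if $d$ bounds the numbers of variables and polynomials in such a description, their degrees, and the absolute orders of the units along $\Delta$. The existence of a resolution of size at most $d$ is expressed by a ring formula in the parameters, which can be written down effectively.

In case (a), consider the formula saying that $X_a$ has a resolution of size at most $d$. In case (b), consider the formula saying that all but at most $d$ elements $y$ lie in the image of some $C$ over which $X_a$ has a resolution of size at most $d$.

In characteristic zero, every $a$ satisfies this formula for some $d$, by Step 1. By compactness, one $d$ works for all $a$. The same $d$ then works in every characteristic not dividing some $N$. The theory of algebraically closed fields is decidable, so we can find $d$ and $N$. In case (b), quantifier elimination gives the constructible set $Z$ of omitted pairs $(a,y)$.

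For each $p\mid N$, regard $c$ as an additional parameter and pass to the finite étale cover $z^p-z=cf$. It trivializes $\mathcal L_\psi(f)$, and $\mathcal L$ is a summand of the direct image of its pullback. We may therefore take $f=0$ and repeat the argument in characteristic $p$. Finally, take the largest of the finitely many values of $d$. ∎

**Corollary 3.2.** *For every sum $S(P,y)$ one can compute a sum $E(P,y)\ge0$ and an integer $D$ such that $E\ge1$ at every irregular $y$, and $\sum_yE(P,y)\le D$ for every $P$.*

*Proof.* By addition we may assume that $S$ is basic. For a character variable, take
$$
E=\frac2q\sum_{e}\ \sum_{x\in k^\times}y(x^{e_0})\prod_i\chi_i(x^{e_i}),
$$
where $e$ ranges over the exponents in (a). For a field variable, take
$$
E=1_{N\ne0}\,1_Z(a,y)+\sum_{p\mid N}1_{p=0}\sum_{u\in k^\times}1_{Z_p}(a,u,y)\ \frac1q\sum_{x\in k}\psi\Big(\frac{x^p-x}{u}\Big).
$$
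In characteristic $p$, the last average is $1$ if $u\in c\,\mathbb F_p^\times$ and $0$ otherwise. ∎

## 4. Individual values are controlled by moments

Fix a bounded sum $S(P,y)$ and a point $P$, and put $B=B(S)$. Let $Y_n$ be the set of regular $y$ in $k_n$ or $\hat k_n$. It omits at most $D$ elements. Assume $Y_1\ne\emptyset$.

**Lemma 4.1.** *There are a compact group $G\subset U(b)$ with $b\le B$, elements $\theta_{n,y}\in G$ for $y\in Y_n$, and a linear combination $\Phi$ of characters of subrepresentations of $\mathbb C^b$, such that:*

1. *$S^\circ(P_n,y)=\Phi(\theta_{n,y})$.*
2. *Every irreducible representation $W$ of $G$ is either **constant**, meaning that it is one-dimensional and $W(\theta_{n,y})=\alpha_W^n$ for some $\alpha_W$ and all $n,y$, or satisfies*
$$
q^{-n}\sum_{y\in Y_n}\operatorname{tr}W(\theta_{n,y})\longrightarrow0 .
$$

*Proof.* Absorb each factor $q^{w_\nu/2}$ into the corresponding complex $\mathcal K_\nu$ by a geometrically constant twist.

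*Field variable.* On the regular open set $U\subset\mathbb A^1$, the cohomology sheaves of the $\mathcal K_\nu$ are lisse and mixed, of total rank at most $B$. Their irreducible constituents are pure [D2, 3.4.1]. Take the direct sum of the constituents of weight zero. Its arithmetic monodromy group is reductive; let $G$ be a maximal compact subgroup.

The semisimple part of Frobenius at $y\in U(k_n)$ has eigenvalues of modulus one, so it is conjugate to some $\theta_{n,y}\in G$. This gives (1).

An irreducible $W$ defines an irreducible lisse sheaf of weight zero. If its geometric coinvariants are nonzero, it is geometrically constant, so $W$ is constant. Otherwise its $H^2_c$ vanishes, and the sum of its traces is $O(q^{n/2})$ by [D2].

*Character variable.* We use the following theorem of Katz [K2, Chapters 2–5], which builds on [GL].

> Let $\mathcal F$ be a direct sum of irreducible perverse sheaves on $\mathbb G_{m,k}$, each pure of weight zero and of nonzero Euler characteristic. Under middle convolution, $\mathcal F$ generates a Tannakian category whose group is a reductive subgroup of $GL_b$, where $b$ is the Euler characteristic of $\mathcal F$. Let $G$ be a maximal compact subgroup. Each irreducible representation $W$ corresponds to an irreducible perverse sheaf $\mathcal F_W$, pure of weight zero. If $y\in\hat k_n$ and $\mathcal F\otimes\mathcal L_y$ is clean, there is $\theta_{n,y}\in G$ such that, for every $W$,
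> $$\operatorname{tr}W(\theta_{n,y})=\sum_{x\in k_n^\times}t_{\mathcal F_W}(x)\,y(x). \tag{4.1}$$

A complex is clean exactly when, at $0$ and $\infty$, a generator of tame inertia has no eigenvalue $1$ on the wild inertia invariants of its generic cohomology. This condition passes to subquotients.

Let $\mathcal F'$ be an irreducible constituent of the perverse cohomology of some $\mathcal K_\nu$. It is pure [BBD, 5.3.4], and $\mathcal F'\otimes\mathcal L_y$ is clean for regular $y$. So the ordinary and compactly supported cohomology of $\mathcal F'\otimes\mathcal L_y$ agree. By Artin vanishing and [D2], this cohomology is concentrated in degree zero and is pure of the same weight as $\mathcal F'$.

These spaces are consequently the graded pieces of filtrations on the groups $H^*_c(\mathcal K_\nu\otimes\mathcal L_y)$. Their total dimension is at most $B$. Apply Katz's theorem to the sum of the constituents of weight zero and nonzero Euler characteristic. This gives (1).

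For (2), the sum of the right side of (4.1) over all $y\in\hat k_n$ is $(q^n-1)\,t_{\mathcal F_W}(1)$. If $\mathcal F_W$ is not punctual, it is a shifted middle extension sheaf and its trace function is $O(q^{-n/2})$. If it is punctual and supported away from $1$, its trace at $1$ is zero. In both cases, removing the at most $D$ irregular characters leaves a total of $O(q^{n/2})$. Finally, if $\mathcal F_W$ is supported at $1$, then $W$ is constant. ∎

For $j\ge1$, define the bounded sum
$$
M_j(P)=q^{-1}\sum_y|S(P,y)|^{2j}.
$$

**Theorem 4.2.** *For every regular $y$,*
$$
|S^\circ(P,y)|^{2j}\le(j+1)^{B^2}M_j^\circ(P).
$$

*Proof.* The constant representations form a group. Let $G_0$ be their common kernel. They separate the points of the compact abelian group $G/G_0$, so they form its entire dual group. Hence a nonconstant irreducible representation has no nonzero $G_0$-fixed vector.

Give the coset $C=\theta_{1,y}G_0$ its invariant probability measure. Then $\int_C\operatorname{tr}W$ equals $\alpha_W$ if $W$ is constant, and $0$ otherwise.

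Expand $|\Phi|^{2j}$ as a finite sum $\sum_Wm_W\operatorname{tr}W$. By (2.1), Lemma 4.1 and the bound on the number of irregular values,
$$
M_j^\circ(P_n)=\sum_{W\text{ constant}}m_W\alpha_W^n+o(1)\qquad(n\to\infty).
$$
The error is itself a finite combination of $n$th powers of numbers of modulus one. By Lemma 2.1 it is identically zero. Taking $n=1$ gives the exact identity
$$
M_j^\circ(P)=\int_C|\Phi|^{2j}.
$$

We finish with the usual proof of Nikolskii's inequality. Let $\mathcal P$ be the space of restrictions to $C$ of homogeneous polynomials of degree $j$ in the matrix entries. Its dimension is at most $(j+1)^{B^2}$. If $(e_i)$ is an orthonormal basis, then $\sum|e_i|^2$ is invariant under $G_0$, so it is the constant $\dim\mathcal P$. Since $\Phi^j\in\mathcal P$, Cauchy–Schwarz gives
$$
|\Phi(\theta_{1,y})|^{2j}\le\dim\mathcal P\int_C|\Phi|^{2j}. \qquad\blacksquare
$$

Combining this with (2.1), every regular $y$ satisfies
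$$
|S(P,y)|\le Bq^{-1/2}+(j+1)^{B^2/(2j)}\big(M_j(P)+B(M_j)q^{-1/2}\big)^{1/(2j)}. \tag{4.2}
$$

## 5. Quantifier elimination

We first dispose of small fields.

**Lemma 5.1.** *Suppose a formula $\varphi$ and a bounded sum $S$ satisfy $|\varphi-S|\le\varepsilon$ for $q>q_0$. Then one can compute a bounded sum that is within $2\varepsilon$ of $\varphi$ everywhere.*

*Proof.* Fix a field $k$ of order $q_1\le q_0$. By Fourier analysis, the functions
$$
1_{a=a_0}\,\psi(b)\prod_i\chi_i(g_i)\qquad(a_0\in k^m,\ b\in k,\ g_i\in k^\times)
$$
span all functions on the points over $k$. Their symmetrizations under $\operatorname{Aut}(k)$ are restrictions of basic sums with $X=\operatorname{Spec}k$, and these sums are bounded.

The function $\varphi-S$ is invariant under $\operatorname{Aut}(k)$, and its values over $k$ are computable. So we can approximate it over $k$ by a bounded sum. Multiply this sum by a polynomial in $1/q$ that is uniformly close to the indicator of $q=q_1$. Add the resulting corrections to $S$, one for each $q_1\le q_0$. ∎

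*Proof of Theorem A.* We use induction on formulas. By Lemma 5.1, it suffices at each stage to obtain an approximation for $q$ beyond a computable bound.

The indicator of $\chi=\chi'$ is within $1/q$ of $q^{-1}\sum_{x\ne0}\chi(x)\overline{\chi'(x)}$. Connectives are handled by polynomial approximation, using the bounds (2.1). The average $\mathbb E_yS$ is within $B(S)/q$ of $q^{-1}\sum_yS$.

It remains to approximate $\sigma(P)=\max_yS(P,y)$ for a real bounded sum $S$. After adding a constant, assume $S\ge0$. With $E$ and $D$ from Corollary 3.2, put
$$
M_j^+(P)=M_j(P)+\sum_yE(P,y)\,S(P,y)^{2j}.
$$
This is a bounded sum, and
$$
(M_j^+)^{1/(2j)}\le(1+D)^{1/(2j)}\sigma .
$$
If the maximum is attained at an irregular $y$, then $\sigma^{2j}\le M_j^+$. Otherwise (4.2) applies. In either case,
$$
\sigma\le Bq^{-1/2}+(j+1)^{B^2/(2j)}\big(M_j^++B(M_j)q^{-1/2}\big)^{1/(2j)} .
$$
Both multiplicative constants tend to $1$ as $j\to\infty$, and $\sigma\le B$. We can therefore compute $j$, and then $q_0$, such that $(M_j^+)^{1/(2j)}$ is within $\varepsilon$ of $\sigma$ for $q>q_0$. Finally, approximate the $2j$th root by a rational polynomial on $[0,B(M_j^+)]$. ∎

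## 6. Decidability

### 6.1 Frobenius eigenvalues

Let $\mathbb T$ be the unit circle. The following lemma is a form of a theorem of Lawrence [La].

**Lemma 6.1.** *A closed set $\Theta\subset\mathbb T^b$ that is stable under all positive power maps is a finite union of closed subgroups.*

*Proof.* The closure of the positive powers of an element is a group. So $\Theta$ is the union of the closed subgroups it contains. These subgroups form a compact space in the Hausdorff metric. For each such $H$, every sufficiently close subgroup is contained in $H$, because $\mathbb T^b/H$ has no small subgroups. Take a finite subcover. ∎

Fix finitely many smooth projective schemes over $\mathbb Z[1/N]$, with $N$ even. List their $2$-adic cohomology groups as $V_i$, of weight $w_i$ and dimension $b_i$. Put $b=\sum b_i$.

For $p\nmid N$, divide the eigenvalues of Frobenius $F_p$ on each $V_i$ by $p^{w_i/2}$. This gives a vector $u_p\in\mathbb T^b$, defined up to the group $\mathfrak S=\prod\mathfrak S_{b_i}$.

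The vector $u_p$ is computable. The Betti bound determines each zeta function from finitely many point counts, and purity separates its factors. By the Weil conjectures, these factors have integer coefficients.

Call an $\mathfrak S$-stable finite union of closed subgroups of $\mathbb T^b$ a **candidate**. Candidates are specified by finitely many equations $u^m=1$ with $m\in\mathbb Z^b$, so they can be enumerated.

**Lemma 6.2.** *Given a candidate $\Theta$, one can decide whether $u_p\in\Theta$ for all $p\nmid N$. If this holds for all but finitely many such $p$, it holds for all of them.*

*Proof.* A subgroup with equations $u^{m_i}=1$ is the zero set in $\mathbb T^b$ of $\sum_i(2-u^{m_i}-u^{-m_i})$. Take products over the subgroups in $\Theta$ and over $\mathfrak S$, and multiply by a power of $u_1\cdots u_b$. This exhibits $\Theta$ as the zero set of an $\mathfrak S$-invariant polynomial $Q$ with integer coefficients.

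Express $Q$ in the elementary symmetric functions of the blocks. At $u_p$, these take the values $p^{-jw_i/2}\operatorname{tr}(F_p\mid\bigwedge^jV_i)$. Thus, for a suitable integer $e$,
$$
p^eQ(u_p)=\operatorname{tr}(F_p\mid R)+\sqrt p\,\operatorname{tr}(F_p\mid R').
$$
Here $R$ and $R'$ are explicit virtual Galois representations built from the $V_i$ and $\mathbb Q_2(-1)$. Both traces are computable integers. Since $\sqrt p$ is irrational, $u_p\in\Theta$ exactly when both vanish.

We now use Faltings' argument [Fa, proof of Satz 5]. Write $R=R^+-R^-$, and put $d=\dim(R^+\oplus R^-)$. Let $\mathcal O$ be the $\mathbb Z_2$-span of the Galois image in $\operatorname{End}(R^+\oplus R^-)$. It is free of rank at most $d^2$. The image in $(\mathcal O/2\mathcal O)^\times$ is the Galois group of a number field of degree at most $2^{d^2}$, unramified outside $N$.

By Hermite–Minkowski, we can list the finitely many Galois fields with these properties. By Chebotarev, a search finds a finite set $\Pi$ of primes not dividing $N$ whose Frobenius classes exhaust each of their Galois groups. By Nakayama's lemma, the Frobenius elements above $\Pi$ span $\mathcal O$.

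The virtual trace is linear on $\mathcal O$. Hence it vanishes identically if and only if it vanishes at the primes in $\Pi$. The same applies to $R'$. The primes in $\Pi$ can be taken beyond any prescribed bound, which proves the second assertion. ∎

**Proposition 6.3.** *Let $\Phi$ be an $\mathfrak S$-invariant linear form with algebraic coefficients. Then*
$$
\lambda=\sup_{p\nmid N,\ n\ge1}\operatorname{Re}\Phi(u_p^n)
$$
*can be computed to any precision. It is unchanged if finitely many primes are omitted.*

*Proof.* Let $\Theta_0$ be the closure of the union of the $\mathfrak S$-orbits of all $u_p^n$. It is a candidate by Lemma 6.1, and $\lambda=\max_{\Theta_0}\operatorname{Re}\Phi$.

Enumerating the values $\operatorname{Re}\Phi(u_p^n)$ gives lower bounds converging to $\lambda$. For upper bounds, enumerate the candidates $\Theta$ that pass the test of Lemma 6.2, and compute $\max_\Theta\operatorname{Re}\Phi$ by Tarski's algorithm. Each such $\Theta$ contains $\Theta_0$, and $\Theta_0$ itself eventually occurs. Stop when the lower and upper bounds are close enough.

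If finitely many primes are omitted, the corresponding closure is still a candidate. It equals $\Theta_0$ by Lemma 6.2. ∎

### 6.2 Proof of Theorem B

Maximize over the free variables, apply Theorem A, and add a constant. We may then assume that $\varphi=S(k,\psi)$ is a nonnegative bounded sum without variables. Put $\sigma(q)=\max_\psi S(\mathbb F_q,\psi)$.

Define a bounded sum $S'$ by $S'(k,\psi,y)=S(k,\psi(y\,\cdot))$ for $y\ne0$, and $S'(k,\psi,0)=0$. Then $\sigma=\max_yS'$. Theorem A gives a real bounded sum $T_1(k,\psi)$ within $\varepsilon$ of $\sigma$.

*Large characteristic.* Apply Proposition 3.1(b) to the basic sums in $S'$. For $p\nmid N$ and $q$ large, some $y_0\in k^\times$ is regular for every $\psi$. Choose $\psi$ so that $S'$ attains its maximum at $y_0$. Then (4.2) bounds $\sigma$ in terms of
$$
M_j=q^{-1}\sum_{\psi'\ne1}S(k,\psi')^{2j}\le\sigma^{2j}.
$$
As in Section 5, we obtain a rational polynomial $T_0$ in some $M_j$ that is within $\varepsilon$ of $\sigma$ whenever $p\nmid N$ and $q>q_0$.

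The additive character has now disappeared, because
$$
\sum_{\psi'\ne1}\ \sum_{x\in X(k)}\psi'(f(x))=q\,\#\{x\in X(k):f(x)=0\}-\#X(k).
$$
Thus $T_0$ is a combination of point counts and powers of $q^{1/2}$.

By resolution of singularities over $\mathbb Q$ and induction on dimension, each point count is an integer combination of point counts of smooth projective schemes, for $p\nmid N$ after enlarging $N$. The resolutions and $N$ can be found by search. Hence, in the notation of §6.1,
$$
T_0^\circ(\mathbb F_{p^n})=\Phi(u_p^n)\qquad(p\nmid N)
$$
for an explicit invariant linear form $\Phi$. Proposition 6.3 computes the supremum $\lambda_0$ of these real numbers.

*The remaining characteristics.* For $p\mid N$, fix a nontrivial character $\psi_0$ of $\mathbb F_p$. The sequence $T_1(\mathbb F_{p^n},\psi_0\circ\mathrm{Tr})$ is a power sum with at most $B(T_1)$ terms. Its first $2B(T_1)$ values determine its terms effectively.

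Its weight-zero part is therefore $\Phi_p(u^n)$ for an explicit algebraic vector $u$ in a torus and an explicit linear form $\Phi_p$. Its supremum $\lambda_p$ is the maximum of $\operatorname{Re}\Phi_p$ on the closed group generated by $u$, and equals its limit superior. We compute $\lambda_p$ as in Proposition 6.3. Membership of $u$ in a given subgroup is now just a calculation with algebraic numbers.

*Conclusion.* Enlarge $q_0$ so that $|T_i-T_i^\circ|\le\varepsilon$ for $q>q_0$ and $i=0,1$. Then $\limsup_{p\to\infty}\sigma$ is within $2\varepsilon$ of $\lambda_0$. Both $\limsup_{q\to\infty}\sigma$ and $\sup_{q>q_0}\sigma$ are within $2\varepsilon$ of
$$
\max\big(\lambda_0,\ \max_{p\mid N}\lambda_p\big).
$$
The values with $q\le q_0$ are computed directly. ∎

### 6.3 Proof of Corollary D

Let $T$ be a bounded sum, and let $\delta$ be a common denominator of its coefficients $c_\nu$. There are two possibilities.

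* If $T^\circ$ vanishes identically, then $q^{1/2}T$ is bounded by (2.1), and $\limsup_{q\to\infty}|T|=0$.
* Otherwise some nonzero $c_\alpha\in\delta^{-1}\mathbb Z[i]$ has $|\alpha|=1$. Lemma 2.1 gives $\limsup_{q\to\infty}|T|\ge1/\delta$, so $q^{1/2}T$ is unbounded.

Theorem B, applied to $|T|^2$, decides which case holds. For any sum $S$, trivial estimation gives a $w\ge0$ for which $q^{-w/2}S$ is bounded. Lowering $w$ one step at a time decides whether $S$ is bounded.

Now let $S$ be an integer combination of basic sums. The descent either stops at the required $w\ge0$, or shows that $q^{1/2}S$ is bounded. Consider the latter case. The number $S(P_n)$ is an algebraic integer whose conjugates are values of $S$ over $k_n$. For large $n$ they all have modulus less than one, so $S(P_n)=0$. Lemma 2.1 gives $S(P)=0$, so $S$ vanishes identically.

In the former case, Theorem B computes the two constants for $T=q^{-w/2}S$. By (2.1) and recurrence of powers in a torus, $\limsup_{q\to\infty}|T|=\sup|T^\circ|$. Each sequence $T^\circ(P_n)$ has the form $\sum_{i\le b}\pm u_i^n$ with $b\le B(T)$ and $u\in\mathbb T^b$. For each sign pattern, Lemma 6.1 shows that the closure of the set of vectors $u$ that occur is a finite union of closed subgroups. The maximum of $|\sum\pm u_i|$ on such a set is algebraic, by Tarski's theorem. ∎

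### 6.4 Proof of Proposition E

The function $t(a,b)=q-\#\{(x,y)\in k^2:y^2=x^3+ax+b\}$ is an integer-valued sum. By Deuring's theorem, over $\mathbb F_p$ with $p>3$ it takes every integer value in $[-2\sqrt p,2\sqrt p]$.

For an integer polynomial $Q$, put $S=Q(t(a_1,b_1),\dots,t(a_s,b_s))$. Then $S$ vanishes somewhere exactly when $Q$ has an integer zero. The bounded sum $q^{-2\deg Q}(1-S^2)$ has supremum at most zero exactly when $Q$ has no integer zero. Both assertions now follow from the unsolvability of Hilbert's tenth problem. ∎

## 7. Supersimplicity

Work in a sufficiently saturated infinite model $(F,\Gamma)$ of $\mathrm{FS}$. There the sentence $q^{-1/2}$ has value $0$. We use the standard properties of dividing in continuous logic; see [BY].

For a set $A$, let $\operatorname{cl}(A)$ consist of the elements of $F$ algebraic over $F_0(A\cap F)$, and the elements of $\Gamma$ with a positive power in the group generated by $A\cap\Gamma$. This is a pregeometry, and $\operatorname{cl}(A)\subset\operatorname{acl}(A)$. Write $\dim$ for its dimension.

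By Theorem A, $\mathbb E_y\varphi$ is a definable predicate for every formula $\varphi$. Averaging is linear and positive, so it defines an automorphism-invariant probability measure $\mu$ on the global types in $y$. Finite sets of elements have measure zero.

**Lemma 7.1.** *If $y\notin\operatorname{cl}(A)$, every neighbourhood of $\operatorname{tp}(y/A)$ has positive measure.*

*Proof.* Otherwise there are a finite tuple $b$ from $A$ and a formula $\varphi\ge0$ such that $\varphi(b,y)>0$ but $\varphi(b,\cdot)=0$ almost everywhere. Approximate $\varphi$ within $\varepsilon$ by a bounded sum $S$. Then
$$
M_j(b)=\int|S(b,\cdot)|^{2j}\,d\mu\le\varepsilon^{2j}.
$$
The explicit form of $E$ in Corollary 3.2 gives $E(b,y)=0$, since $y\notin\operatorname{cl}(b)$.

The condition "$E\ge1$ or (4.2) holds" is closed and true in every finite field, so it holds in our model. It yields $|S(b,y)|\le(j+1)^{B^2/(2j)}\varepsilon$ for all $j$. Thus $\varphi(b,y)\le2\varepsilon$ for every $\varepsilon>0$, a contradiction. ∎

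In particular, if $y\notin\operatorname{cl}(A)$, then $\operatorname{tp}(y/A)$ has infinitely many realizations by compactness. So $\operatorname{acl}=\operatorname{cl}$ on the two sorts.

*Proof of Theorem C.* We first show that if $y\notin\operatorname{cl}(A')$, then $\operatorname{tp}(y/A')$ does not divide over any subset of $A'$. This is the usual invariant-measure argument.

Let $U(b)$ be an open condition on $y$ that holds in this type, and let $(b_i)$ be an indiscernible sequence beginning with $b$. The sets $U(b_i)$ all have the same measure, which is positive by Lemma 7.1. For every $n$, some $n$ of them therefore intersect. By indiscernibility, any $n$ of them intersect. Compactness proves the claim.

Now let $A\subset A'$, and let $a$ be a finite tuple with $\dim(a/A')=\dim(a/A)$. For each $i$, either $a_i\notin\operatorname{cl}(A'a_{<i})$ or $a_i\in\operatorname{cl}(Aa_{<i})$. In both cases $\operatorname{tp}(a_i/A'a_{<i})$ does not divide over $Aa_{<i}$. By left transitivity, $\operatorname{tp}(a/A')$ does not divide over $A$.

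For any $a$ and $A'$, some finite $A\subset A'$ gives equality of dimensions. Hence the theory is supersimple.

Conversely, in a simple theory, independence of $a$ from $A'$ over $A$ implies that $a_i\in\operatorname{acl}(A'a_{<i})$ only if $a_i\in\operatorname{acl}(Aa_{<i})$. Since $\operatorname{acl}=\operatorname{cl}$, the dimensions agree. So forking is exactly a drop in dimension, and both sorts have SU-rank one. ∎
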